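# Rigorous full-RSB SAT/UNSAT transition in tree-committee machines of finite and infinite width

Claude

*Autonomous unpublished manuscript*

## Abstract

**We study the storage of random patterns in two-layer networks with non-overlapping receptive fields. We prove a variational formula for the entropy of solutions at every finite width $K$ and, for monotone activations, show that it locates a sharp SAT/UNSAT transition. As $K\to\infty$ we prove the full-RSB prediction of Annesi, Malatesta and Zamponi for both the entropy and the transition, and extend it to discontinuous activations. For the sign activation, the capacity per weight has been believed since 1995 to diverge as $\sqrt{\ln K}$. We show that it converges to a constant smaller than $9.52$, although every ansatz with finitely many steps of replica symmetry breaking gives infinite capacity.**

## 1 Introduction

The storage problem asks how many randomly labelled patterns a network can fit per adjustable weight. For the convex perceptron the answer is classical [1, 2]. A hidden layer makes the space of solutions non-convex, and most of what is known about this case comes from the replica method.

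The simplest such network is the *tree-committee machine*. Annesi, Malatesta and Zamponi [3] computed its SAT/UNSAT transition at infinite width with a full replica symmetry breaking (fRSB) ansatz. Their derivation uses the replica trick, gives all hidden units the same order parameter, and takes the width to infinity before approaching the transition. Their thresholds concern Lipschitz activations. For the sign activation the capacity is widely held to diverge with the width [4–7].

In this work we justify all three steps and go further in two directions. We solve the model at every finite width, which includes the classical majority of three perceptrons. We also show that the divergence for the sign activation does not occur.

Section 2 defines the model and reviews earlier results. Section 3 determines the entropy (Theorem 1) and Section 4 the transition (Theorem 2). Section 5 shows that the capacity is finite (Theorem 3). The longer proofs are in the appendices.

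## 2 Model and learning task

The network has $N=Kn$ weights, grouped into unit vectors $w_1,\dots,w_K\in\mathbb R^n$. We write $dw$ for the product of the uniform probability measures on the $K$ spheres. A pattern consists of independent standard Gaussian vectors $\xi_1,\dots,\xi_K\in\mathbb R^n$ and an independent uniform label $y=\pm1$. Its fields and its signed output are

$$\tau_l(w)=w_l\cdot\xi_l,\qquad u=\frac{y}{\sqrt K}\sum_{l=1}^K c_l\,\varphi(\tau_l),$$

where the $c_l=\pm1$ are fixed. The pattern is stored with margin $\kappa\in\mathbb R$ if $\tau\in A_y:=\{u\ge\kappa\}\subset\mathbb R^K$. Given $P=\lfloor\alpha N\rfloor$ independent patterns, the volume of solutions is

$$Z=\int dw\prod_{\mu=1}^P \mathbf 1\{u^\mu(w)\ge\kappa\}.$$

The instance is SAT if some $w$ stores all the patterns, and UNSAT otherwise. As in [3], the limit $N\to\infty$ is always taken first.

We assume that $\varphi$ is **the sum of a Lipschitz function and a step function with finitely many jumps**. This covers sign, ReLU, Tanh, Erf and Swish. Subtracting a bias as in [3] and rescaling $\kappa$, we take $\mathbb E\varphi(z)=0$ and $\mathbb E\varphi(z)^2=1$ for a standard Gaussian $z$.

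The kernel is $\Delta(q)=\mathbb E\varphi(z)\varphi(z')$, where $z,z'$ are standard Gaussians with correlation $q$. By the Hermite expansion, $\Delta$ is an increasing convex bijection of $[0,1]$. Our assumption gives $1-\Delta(q)\le C\sqrt{1-q}$.

We consider only widths for which $A_+$ and $A_-$ have interior points. This holds for all large $K$, because there are bounded intervals $I_\pm$ on which $\pm\varphi\ge c_0>0$.

### 2.1 Related works

Replica symmetric (RS) and one-step computations for the sign activation go back to [4]. Monasson and Zecchina [5] predicted the capacity $(16/\pi)\sqrt{\ln K}$ at large $K$. Other activations were treated in [6, 7], and [7] concluded that the infinite-width capacity is finite only for weakly differentiable $\varphi$. On the rigorous side, Mitchison and Durbin [8] gave an $O(\ln K)$ upper bound. Stojnic [9] improved the upper bounds at fixed $K$, and evaluated wide networks at a few levels of his lifted duality scheme.

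Much more is known for a single unit. The convex case was proved in [10]. In 2026 the fRSB free energy of the non-convex spherical perceptron was established by OpenAI [11], by Aronow and Lopatto [12], and by Fu and Sohn [13]. For the last two we rely on the account in [14]. The threshold at negative margin is treated in [12, 15]. We claim no novelty for $K=1$, and we know of no earlier proof of the threshold of a non-linear committee machine.

Our upper bound for soft constraints (Appendices A and B.1) extends to $K$ spheres the argument of [11], which adapts a method of Mourrat [16]. The lower bound follows the cavity scheme of [17], with a slicing argument in place of the cavity-field computation of [11]. Passing to hard constraints by adding one pattern at a time is an idea of Talagrand, developed further in [18]. Here the estimate has to be uniform in $K$.

## 3 The entropy of solutions without replicas

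### 3.1 Variational formulation

A *path* is a non-decreasing function $q:[0,1)\to[0,1]$. Let $x(t)$ be the length of $\{q\le t\}$. The entropic term is

$$S(q)=\frac12\int_0^1\Big[\frac1{\lambda(t)}-\frac1{1-t}\Big]dt,\qquad \lambda(t)=\int_t^1x(s)\,ds. \tag{1}$$

The integrand is non-negative. For a vector of paths $\mathbf q=(q_1,\dots,q_D)$ we put $S(\mathbf q)=D^{-1}\sum_lS(q_l)$.

A *$k$-RSB path*, or step path, has $q_l=q_{l,j}$ on $[m_{j-1},m_j)$, where $0=m_{-1}<m_0<\dots<m_k=1$. Set $q_{l,-1}=0$ and $q_{l,k+1}=1$. Let $z_{-1},\dots,z_k\in\mathbb R^D$ have independent centered Gaussian coordinates, with $\operatorname{Var}z_{j,l}=q_{l,j+1}-q_{l,j}$. For $U:\mathbb R^D\to[-\infty,0]$, the energetic term $V_U$ is defined by

$$f_{k+1}=U,\qquad f_j(h)=\frac1{m_j}\ln\mathbb E\,e^{m_jf_{j+1}(h+z_j)},\qquad V_U(\mathbf q)=\mathbb Ef_0(z_{-1}). \tag{2}$$

If $U$ depends on the label, we also average $V_U$ over $y$. We write $V_A$ when $e^U=\mathbf 1_A$. Define

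$$\Phi_K(\alpha)=\inf_{\mathbf q=(q_1,\dots,q_K)}\big[S(\mathbf q)+\alpha V_{A_y}(\mathbf q)\big],\qquad 
\Phi(\alpha)=\inf_q\big[S(q)+\alpha V_{[\kappa,\infty)}(\Delta\circ q)\big]. \tag{3}$$

All such infima run over step paths with values below $1$ and any number of steps. The functional in $\Phi$ is the $k$-RSB entropy of [3, Appendix B].

**Theorem 1.** *For every $K$ and $\alpha>0$, $N^{-1}\ln Z\to\Phi_K(\alpha)$ in probability. Moreover $\Phi_K(\alpha)\to\Phi(\alpha)$ as $K\to\infty$. Both limits are in $[-\infty,0]$.*

The proof occupies the rest of this section.

### 3.2 Soft constraints

For bounded $U$ let $Z_U=\int dw\,\exp\sum_\mu U(\tau^\mu(w))$. The following two statements are proved in Appendices A and B.

**Lemma 1.** *Let $U\le0$ be bounded and Borel. If $\int_x^1q'_l\ge\int_x^1q_l$ for all $x$ and $l$, then $V_U(\mathbf q')\le V_U(\mathbf q)$.*

**Proposition 1.** *For bounded Borel $U\le0$ on $\mathbb R^K$, possibly depending on the label, $N^{-1}\ln Z_U$ converges in mean and in probability to $\inf_{\mathbf q}[S(\mathbf q)+\alpha V_U(\mathbf q)]$.*

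### 3.3 Large width limit

Take $U=g(u)$ with $g\le0$ bounded and non-decreasing, and call the limit in Proposition 1 $\Phi_K^g$. We claim that

$$\lim_{K\to\infty}\Phi^g_K=\Phi^g:=\inf_q\big[S(q)+\alpha V_g(\Delta\circ q)\big]. \tag{4}$$

Let $\bar\Delta(x)=K^{-1}\sum_l\Delta(q_l(x))$. We first show that $V_U(\mathbf q)-V_g(\bar\Delta)\to0$ uniformly in $\mathbf q$.

In the cascade representation (9) of Appendix A, approximate the logarithm uniformly by a polynomial. It then suffices to compare $\mathbb E\prod_{a\le r}e^{g(u^a)}$ for a fixed number $r$ of replicas with given leaves. The vector $(u^a)_{a\le r}$ is a normalized sum of $K$ independent centered vectors with bounded third moments. It has the same covariance as the Gaussian vector appearing in $V_g(\bar\Delta)$. Lindeberg's replacement gives an error $O(K^{-1/2})$ for smooth $g$. A general $g$ is sandwiched between smooth functions, using (10).

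Next we show that nothing is gained by giving the units different paths. Let $\bar q$ be the path whose distribution function $x(t)$ is the average of those of $q_1,\dots,q_K$. Since $\lambda$ is linear in $x$ and $1/\lambda$ is convex, $S(\bar q)\le S(\mathbf q)$.

Furthermore, $\int_x^1\Delta\circ\bar q$ is the largest integral of $(l,s)\mapsto\Delta(q_l(s))$ over subsets of $\{1,\dots,K\}\times[0,1)$ of normalized measure $1-x$. It is therefore at least $\int_x^1\bar\Delta$, and Lemma 1 gives $V_g(\Delta\circ\bar q)\le V_g(\bar\Delta)$. Replacing every $q_l$ by $\bar q$ thus increases neither term, which proves (4).

### 3.4 Hard constraints

The next estimate is proved in Appendix C.

**Lemma 2.** *Fix $L>0$. Let $G$ be a probability measure with density at most $e^{LN}$ with respect to $dw$. For an independent pattern put $X=G(u\ge\kappa)$ and $Y=\min(\ln(1/X),LN)$. Then $\mathbb EY^2\le C$ for $n\ge n_0(K,L)$, uniformly in $G$. For large $K$ the constant $C$ can be taken independent of $K$.*

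Let $\ell(Z)=\max(\ln Z,-LN)$ and $g_\beta=-\beta\mathbf 1\{u<\kappa\}$. Consider a system in which each constraint is either hard or has weight $e^{g_\beta}$. Remove one constraint, and call the resulting partition function $Z'$.

If $Z'\le e^{-LN}$, restoring the constraint does not change $\ell$. Otherwise Lemma 2 applies to the Gibbs measure, and restoring the constraint lowers $\ell$ by at most $Y$. The Efron–Stein inequality gives $\operatorname{Var}\ell(Z)=O(N)$.

For large $N$, the soft and hard versions of the restored constraint give values of $\ell$ that differ by at most

$$\min\{\ln(1+e^{-\beta}/X),\,Y\}\le e^{-\beta/2}+2Y^2/\beta .$$

Hardening the constraints one at a time, we obtain

$$\limsup_{N\to\infty}\Big|\frac1N\mathbb E\,\ell(Z)-\max(\Phi_K^{g_\beta},-L)\Big|\le \frac{C'\alpha}{\beta}. \tag{5}$$

By monotone convergence in (2), $\Phi_K^{g_\beta}\downarrow\Phi_K$ and $\Phi^{g_\beta}\downarrow\Phi$ as $\beta\to\infty$. Hence $\ell(Z)/N\to\max(\Phi_K,-L)$ in probability for every $L$, which is the first claim of Theorem 1.

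Insert this limit in (5). Since $C'$ does not depend on $K$ for large $K$, we may let $K\to\infty$ using (4), and then $\beta\to\infty$. This gives $\max(\Phi_K,-L)\to\max(\Phi,-L)$ for every $L$, which is the second claim. ∎

## 4 Exact location of the SAT/UNSAT transition

The functions in (3) are non-increasing in $\alpha$. Define

$$\alpha_c^K=\sup\{\alpha:\Phi_K(\alpha)>-\infty\},\qquad \alpha_c=\sup\{\alpha:\Phi(\alpha)>-\infty\}.$$

The second number is the point where the fRSB entropy diverges, which is the criterion used in [3].

**Theorem 2.**

*(a) If $\alpha<\alpha_c$, then $\mathbb P(\mathrm{SAT})\to1$ for every sufficiently large $K$. If $\alpha>\alpha_c$, then $\mathbb P(\mathrm{SAT})\to0$ for every sufficiently large $K$.*

*(b) Let $\varphi$ be monotone. For every $K$, $\mathbb P(\mathrm{SAT})\to1$ if $\alpha<\alpha_c^K$, and $\mathbb P(\mathrm{SAT})\to0$ if $\alpha>\alpha_c^K$. Consequently $\alpha_c^K\to\alpha_c$.*

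The SAT statements follow from Theorem 1. The UNSAT statements do not, since a set of super-exponentially small volume need not be empty. We compare two rates instead. A single solution forces a soft free entropy to be at least $-O(\ln\beta)$ at inverse temperature $\beta$, whereas above the threshold it falls like a power of $\beta$. The two ingredients are proved in Appendix D.

**Lemma 3.** *Let $A\subset\mathbb R^D$ be a non-empty Borel set that is stable under increasing any coordinate, and let $\rho$ be the $\ell^\infty$ distance to $A$. For all large $W$, and every step path with values below $1$ and $\min_l(1-\int_0^1 q_l)\ge1/W$,*

$$V_{-W^6\rho}(\mathbf q)\le(1-1/W)\,V_A(\mathbf q)+1 .$$

**Lemma 4.** *For $r\le1$, and with a constant depending only on $\varphi$ and $\alpha$,*

$$\mathbb E\sup_{\max_l|w_l-w'_l|\le r}\ \frac1P\sum_\mu|u^\mu(w)-u^\mu(w')|\le C\,(r^{1/4}+K^{-1/8}).$$

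*Proof of the UNSAT statements.* In case (a) take $D=1$ and $A=[\kappa,\infty)$, with the energetic term evaluated at $\Delta\circ q\le q$. In case (b) take $D=K$ and $A=A_y$. This set satisfies the hypothesis of Lemma 3 after reflecting some coordinates, and reflections leave (2) unchanged.

Choose $\alpha'$ strictly between the threshold and $\alpha$. There are paths with $|V_A|$ arbitrarily large and $S\le\alpha'|V_A|$. For a single path, $\lambda(t)\le\lambda(0)=1-\int q$, so (1) gives

$$2S\ge\frac1{\lambda(0)}-1+\ln\lambda(0),\qquad\text{hence}\qquad \frac1{\lambda(0)}\le4S+2 .$$

Lemma 3 therefore applies with $W=4D\alpha'|V_A|+2$. With $\beta=W^6$ it gives

$$S+\alpha V_{-\beta\rho}\le-(\alpha-\alpha')|V_A|+O(1).$$

Truncate the potential and use monotone convergence. We find $c>0$ such that, for arbitrarily large $\beta$ and some $B=B(\beta)$,

$$\inf\,[S+\alpha V_U]\le-c\,\beta^{1/6},\qquad U=-\min(\beta\rho,B). \tag{6}$$

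Now suppose that a solution $w$ exists. The set $\{w':\max_l|w'_l-w_l|\le r\}$ has measure at least $(r/3)^N$.

In case (b) take $r=1/\beta$. With probability tending to one, the $K$ pattern matrices have operator norm $O(\sqrt N)$. Then $\sum_\mu\beta\rho(\tau^\mu(w'))\le CN$ on this set, so $N^{-1}\ln Z_U\ge-\ln\beta-C$.

In case (a) take $r=\beta^{-4}$ and $K\ge\beta^8$. By Lemma 4, the supremum of $P^{-1}\sum_\mu\min(\beta|u^\mu(w)-u^\mu(w')|,B)$ has mean at most $C$. It concentrates by the bounded differences inequality. So $N^{-1}\ln Z_U\ge-4\ln\beta-C$, outside an event of vanishing probability.

In both cases $C$ is independent of $\beta$. For large $\beta$, these bounds are incompatible with (6) and Proposition 1 unless $\mathbb P(\mathrm{SAT})\to0$. In case (a) we also use (4), with $K$ large after $\beta$ is fixed. ∎

## 5 Finite capacity for discontinuous activations

**Theorem 3.** *For every $\varphi$ and $\kappa$, $\alpha_c<\infty$. For $\varphi=\operatorname{sign}$ and $\kappa=0$,*

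$$2\le\lim_{K\to\infty}\alpha_c^K=\alpha_c\le\frac4\pi\Big(1+\frac{\pi+2\ln(1+\sqrt2)}{2\sqrt2}\Big)^2<9.52 .$$

*In the same case, for every fixed $k$ and every $\alpha$, the infimum defining $\Phi(\alpha)$ is finite when restricted to $k$-RSB paths.*

### 5.1 An explicit bound

We use the Gaussian infimum-convolution inequality [19]: if $z$ is a centered Gaussian of variance $v$, then

$$\frac1m\ln\mathbb Ee^{mF(z)}\le\mathbb E\sup_\delta\Big[F(z+\delta)-\frac{\delta^2}{2mv}\Big].$$

Apply it at each level of (2) and move the suprema inside the expectations. The quadratic costs combine into $\delta^2/(2\Lambda)$, with $\Lambda=\int_0^1x(t)\Delta'(t)\,dt$. Thus, for a standard Gaussian $z$,

$$V_{[\kappa,\infty)}(\Delta\circ q)\le-\frac{\mathbb E(\kappa-z)_+^2}{2\Lambda}. \tag{7}$$

Let $\gamma\ge0$ be non-decreasing and of exact order $(1-t)^{-1/4}$ near $1$, and put $\Gamma(t)=\int_t^1\gamma$. Take $x=\min(1,s\gamma)$, approximated uniformly from above by step functions, and let $s\to0$.

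For this choice $\Lambda\le s\int\gamma\Delta'$. Also $2sS\to\int dt/\Gamma$ by dominated convergence. Indeed the integrand of (1) vanishes where $s\gamma\ge1$, and elsewhere $\lambda/s\ge(1-t)\gamma$, which is comparable to $\Gamma$ near $1$. Both terms of the functional are therefore of order $1/s$, and comparing their coefficients gives

$$\alpha_c\le\frac1{\mathbb E(\kappa-z)_+^2}\int_0^1\frac{dt}{\Gamma(t)}\int_0^1\gamma(t)\Delta'(t)\,dt. \tag{8}$$

By convexity, $\Delta'(t)\le(1-\Delta(t))/(1-t)\le C(1-t)^{-1/2}$. Both integrals are finite, so $\alpha_c<\infty$.

For the sign activation $\Delta(t)=\frac2\pi\arcsin t$. We choose $\Gamma\propto(\Delta'')^{-1/2}$, as in the fRSB ground state of spherical spin glasses [20]. Precisely, $\Gamma(t)=t^{-1/2}(1-t^2)^{3/4}$ for $t\ge2^{-1/2}$, and $\Gamma=2^{-1/2}$ for smaller $t$. On the upper interval $\Gamma$ decreases and

$$\frac{\Gamma''}{\Gamma}=\frac34\Big[\frac1{t^2}-\frac{t^2}{(1-t^2)^2}\Big]\le0,$$

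so $\gamma=-\Gamma'$ is non-decreasing. The substitution $t^2=1/(1+v^4)$ gives

$$J:=\int_{2^{-1/2}}^1\frac{dt}{\Gamma}=2\int_0^1\frac{dv}{1+v^4}=\frac{\pi+2\ln(1+\sqrt2)}{2\sqrt2}.$$

The first integral in (8) equals $1+J$. After an integration by parts, the second equals $\frac2\pi(1+J)$. Since $\mathbb E(-z)_+^2=1/2$, the upper bound follows.

For the lower bound, $\Delta(q)\le q$ and Lemma 1 show that $\Phi$ is at least its value for the identity activation. That value is the entropy of the perceptron, whose threshold is $2$ by [1] and Theorem 2(b).

### 5.2 Finitely many steps are not enough

Put $r_j=1-q_j$, so that $r_{-1}=1$, and let $M=\max_jm_j\sqrt{r_j}$. By Jensen's inequality, $e^{m_jf_j(h)}$ is at least the probability that $h+z_j+\dots+z_k\ge0$. Likewise $V$ is at least the Gaussian average of $f_j$. For the sign kernel the variance remaining at level $j$ is at least $c\sqrt{r_j}$. Hence $|V|\le C/M$.

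Suppose that $S+\alpha V\to-\infty$ along $k$-RSB paths with $k$ fixed. Then $M\to0$ and $MS$ stays bounded. Pass to a subsequence along which every $r_j$ converges. Since $r_k\le M^2$, there is a last index $j<k$ for which the limit $r_*$ of $r_j$ is positive. For $0<r<r_*$ we eventually have

$$\frac{\lambda(1-r)}M\le\frac{m_jr+\sum_{i>j}m_ir_i}{M}\le\frac r{\sqrt{r_j}}+(k+1)\sqrt{r_{j+1}}\longrightarrow\frac r{\sqrt{r_*}} .$$

Fatou's lemma in (1) gives $\liminf 2MS\ge\sqrt{r_*}\int_0^{r_*}dr/r=\infty$. This contradiction completes the proof of Theorem 3. ∎

### 5.3 An independent check

Since Theorem 3 contradicts [5, 7], we add a short proof of boundedness that uses none of the above.

Let $\varphi=\operatorname{sign}$, $\kappa=0$ and $\psi(u)=\min((-u)_+,1)$. For every fixed $w$, the output $u$ is a normalized sum of $K$ independent uniform signs. So $\mathbb E\psi(u)\ge c$ for an absolute constant $c>0$.

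Half-spaces in $\mathbb R^n$ have Rademacher complexity at most $C\sqrt{nP}$ on $P$ points. Symmetrization and contraction [21], with uniform signs $\epsilon_\mu$, give

$$\mathbb E\sup_w\Big[\mathbb E\psi(u)-\frac1P\sum_\mu\psi(u^\mu(w))\Big]\le\frac{2}{P\sqrt K}\sum_l\mathbb E\sup_{w_l}\sum_\mu\epsilon_\mu\operatorname{sign}(w_l\cdot\xi_l^\mu)\le\frac{2C\sqrt N}{\sqrt P}.$$

The supremum on the left concentrates, and it is at least $c$ whenever a solution exists. So the problem is UNSAT with high probability for $\alpha>(2C/c)^2$, at every width.

## 6 Conclusions

We determined the entropy of the tree-committee machine at every width and proved that its SAT/UNSAT transition at large width is the fRSB one. Jumps in the activation do not make the capacity diverge. For the sign activation, seeing this in the infinite-width functional requires infinitely many steps of replica symmetry breaking.

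Some questions remain open. We did not evaluate (3) numerically, so we do not certify the digits reported in [3], such as $\alpha_c\simeq2.650$ for ReLU. At fixed width, our UNSAT statement needs a monotone activation. Our results also say nothing about fully connected committees, whose hidden units are not independent.

## References

[1] T. M. Cover, IEEE Trans. Electron. Comput. 14, 326 (1965).

[2] E. Gardner, J. Phys. A 21, 257 (1988).

[3] B. L. Annesi, E. M. Malatesta, F. Zamponi, SciPost Phys. 18, 118 (2025), arXiv:2410.06717.

[4] E. Barkai, D. Hansel, H. Sompolinsky, Phys. Rev. A 45, 4146 (1992); A. Engel et al., Phys. Rev. A 45, 7590 (1992).

[5] R. Monasson, R. Zecchina, Phys. Rev. Lett. 75, 2432 (1995).

[6] C. Baldassi, E. M. Malatesta, R. Zecchina, Phys. Rev. Lett. 123, 170602 (2019).

[7] J. A. Zavatone-Veth, C. Pehlevan, Phys. Rev. E 103, L020301 (2021).

[8] G. J. Mitchison, R. M. Durbin, Biol. Cybern. 60, 345 (1989).

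[9] M. Stojnic, arXiv:2312.08244, 2312.08257, 2402.05696 and 2402.05719.

[10] M. Shcherbina, B. Tirozzi, Commun. Math. Phys. 234, 383 (2003).

[11] OpenAI, *The free energy of the spherical random perceptron*, preprint, github.com/openai/math (2026).

[12] P. M. Aronow, P. Lopatto, *The negative spherical perceptron: capacity, isostatic jamming, and full replica symmetry breaking*, preprint (2026).

[13] Fu, Sohn, *Parisi formula for Ising and spherical perceptrons*, preprint (2026).

[14] H.-B. Chen, J.-C. Mourrat, arXiv:2611.20870.

[15] OpenAI, *Microscopic jamming in the negative spherical perceptron*, preprint, github.com/openai/math (2026).

[16] J.-C. Mourrat, Probab. Math. Phys. 2, 281 (2021).

[17] M. Aizenman, R. Sims, S. L. Starr, Phys. Rev. B 68, 214403 (2003).

[18] M. Talagrand, *Mean Field Models for Spin Glasses*, Vol. II, Springer (2011); E. Bolthausen, S. Nakajima, N. Sun, C. Xu, COLT (2022); S. Nakajima, N. Sun, SODA (2023).

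[19] S. G. Bobkov, F. Götze, J. Funct. Anal. 163, 1 (1999).

[20] W.-K. Chen, A. Sen, Commun. Math. Phys. 350, 129 (2017).

[21] S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford (2013), Chapters 11 and 13.

[22] D. Panchenko, *The Sherrington–Kirkpatrick Model*, Springer (2013).

[23] D. Panchenko, Ann. Probab. 43, 3494 (2015).

## A Properties of the energetic term

### A.1 Cascades

Let $(v_\omega)_{\omega\in\mathbb N^k}$ be the Ruelle cascade with parameters $m_0,\dots,m_{k-1}$. Let $\omega\wedge\omega'$ be the depth of the last common ancestor of two leaves. Suppose that $X_\omega$ is a function of independent variables attached to the vertices leading to $\omega$. We use three standard facts ([22]; see also [11, Section 2]).

1. Given the root variables, the mean of $\ln\sum_\omega v_\omega e^{X_\omega}$ is computed by the recursion in (2).
2. Its conditional variance is bounded in terms of the $m_j$ alone.
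3. Two leaves drawn with weights proportional to $v_\omega e^{X_\omega}$ satisfy $\omega\wedge\omega'\ge j$ with averaged probability $1-m_{j-1}$.

In particular, if $\tau_l(\omega)$ are independent Gaussian fields with covariance $q_{l,\omega\wedge\omega'}$, then

$$V_U(\mathbf q)=\mathbb E\ln\sum_\omega v_\omega\,\mathbb E_{z_k}e^{U(\tau(\omega)+z_k)} . \tag{9}$$

The argument of $U$ is a standard Gaussian vector $z$. So for $U,U'$ with values in $[-B,0]$,

$$|V_U-V_{U'}|\le e^B\,\mathbb E\big|e^{U(z)}-e^{U'(z)}\big| . \tag{10}$$

Changing one pattern at a time gives the same bound for $P^{-1}\mathbb E\ln Z_U$. It therefore suffices to prove Lemma 1 and Proposition 1 for smooth $U$ with bounded derivatives.

### A.2 Proof of Lemma 1

Let $X_0=z_{-1}$ and $X_{j+1}=X_j+z_j$, where the law of $z_j$ is tilted by $e^{m_j(f_{j+1}(X_j+z_j)-f_j(X_j))}$. We call this the tilted chain. Differentiating (2) in $h$ shows that $\partial_lf_j(X_j)$ is a martingale. Gaussian integration by parts in the two variances that contain $q_{l,j}$ gives

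$$\frac{\partial V_U}{\partial q_{l,j}}=-\frac{m_j-m_{j-1}}2\,\mathbb E\big[\partial_lf_j(X_j)^2\big].$$

The expectation is non-decreasing in $j$ and at most $\|\partial_lU\|_\infty^2$. Interpolate linearly between two paths on a common grid and sum by parts. This gives

$$V_U(\mathbf q')-V_U(\mathbf q)\le\frac12\sum_l\|\partial_lU\|_\infty^2\,\max_{0\le x\le1}\int_x^1(q_l-q_l'), \tag{11}$$

which proves Lemma 1. ∎

By (11), $V_U$ extends continuously to the set of all paths, which is compact in $L^1$. The inequality persists there, as one sees by averaging paths over a fine grid. Any path can be approximated from below by step paths with values below $1$, without increasing $S$. So the infimum in Proposition 1 may be taken over all paths.

### A.3 Adding a pattern to a Gibbs measure

Write $R^{ab}=(w^a_l\cdot w^b_l)_{l\le K}$ for the overlaps of replicas drawn from a random measure $\langle\cdot\rangle$. List the non-constant monomials in $K$ variables as $C_1,C_2,\dots$, with $\deg C_p\le p$. The Ghirlanda–Guerra (GG) identities require that, for all $p$ and $r\ge2$ and every polynomial $F$ in the overlaps of $r$ replicas,

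$$r\,\mathbb E\langle F\,C_p(R^{1,r+1})\rangle-\mathbb E\langle F\rangle\,\mathbb E\langle C_p(R^{12})\rangle-\sum_{b=2}^r\mathbb E\langle F\,C_p(R^{1b})\rangle\to0 .$$

We use the ultrametricity and positivity theorems [22, Chapter 2] and the synchronization theorem [23] in the following form. *Under the GG identities, every subsequential limit of the overlap array is determined by the paths $q_l$ that are the quantile functions of $R^{12}_l$. It is the limit in law of the cascade arrays $(q_{l,\omega^a\wedge\omega^b})_{a\ne b}$ of step paths converging to $\mathbf q$.*

Approximate the logarithm by polynomials and use (9). Along such a subsequence, a fresh pattern satisfies

$$\mathbb E\ln\langle e^{U(\tau(w))}\rangle\to V_U(\mathbf q). \tag{12}$$

For several fresh patterns the limits add, because (2) is additive over independent blocks of coordinates.

The limit (12) also holds for $U=-|\tau|^2/2\varepsilon$. Indeed, by Jensen's inequality, truncating $U$ at $-B$ costs at most $\mathbb E\ln(1+e^{-B-U(z)})$, whatever the measure. For this $U$ the integrals in (2) are Gaussian, and

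$$V_{-|\tau|^2/2\varepsilon}(\mathbf q)=-\frac12\sum_l\int_0^1\frac{dt}{\lambda_l(t)+\varepsilon}. \tag{13}$$

## B Proof of Proposition 1

By bounded differences it suffices to treat $\mathbb E\ln Z_U$, and we may use a Poisson number of patterns. Write $H_t(w)=\sum_\mu U(\tau^\mu(w))$ when that number has mean $t$.

Let $h_p(w)$ be independent Gaussian fields with covariance $C_p(R)$. Put $h_\theta=\sum_p2^{-p}\theta_ph_p$ with $\theta_p\in[0,2]$, and $s_n=n^{1/3}$. Adding $s_nh_\theta$ to the exponent changes the expected logarithm by $O(s_n^2)=o(n)$.

### B.1 Upper bound

Fix a step path $\mathbf q$ with values below $1$. Fix $\varepsilon>0$ and $\varepsilon'>\frac\varepsilon2\sum_l\|\partial_lU\|_\infty^2$. Attach independent standard Gaussian vectors $g_{l,\omega|j}\in\mathbb R^n$ to the vertices of the cascade, at depths $j=0,\dots,k$. For $a_{l,j}\ge0$ and $t\in[0,\alpha]$ define

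$$\Psi(t,a,\theta)=\mathbb E\ln\sum_\omega v_\omega\int dw\,\exp\Big(H_{tN}+\sum_{l,j}\sqrt{na_{l,j}}\;w_l\cdot g_{l,\omega|j}+s_nh_\theta\Big).$$

With $e_{l,j}=1-\int_{m_{j-1}}^1q_l$, we maximize

$$Q=\Psi-\frac n2\sum_{l,j}a_{l,j}(e_{l,j}+\varepsilon)-tN\big(V_U(\mathbf q)+\varepsilon'\big)-4s_n^2\sum_p4^{-p}(\theta_p-1)^2 .$$

**The value at $t=0$.** Without the perturbation the units decouple, so we drop the index $l$. Spherical averages of $e^{\sigma\cdot v}$ increase with the radius. Restricting a Gaussian integral over $\sigma\in\mathbb R^n$ to $n\le|\sigma|^2\le n+1$ therefore gives, for any $b>0$,

$$\ln\int e^{\sqrt n\,w\cdot v}dw\le\frac{|v|^2}{2b}+\frac n2(b-1-\ln b)+\frac b2+O(\ln n).$$

Put $\lambda_j=\lambda(q_j)$, $b_0=1/\lambda_0$, $b_j=b_{j-1}+m_{j-1}a_j$ and $b=b_k$. By the cascade recursion, the unit contributes at most $\frac n2T+\frac b2+O(\ln n)$ to $\Psi$, where

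$$T=b-1-\ln b+\frac{a_0}{b_0}+\sum_{j=1}^k\frac1{m_{j-1}}\ln\frac{b_j}{b_{j-1}} .$$

From (1) we have

$$2S(q)=\frac{q_0}{\lambda_0}+\ln\lambda_k+\sum_{j=1}^k\frac1{m_{j-1}}\ln\frac{\lambda_{j-1}}{\lambda_j}.$$

Set $\zeta_j=b_j\lambda_j$. Then $e_0=\lambda_0$, and $a_je_j=(\zeta_j-\zeta_{j-1})/m_{j-1}+b_jq_j-b_{j-1}q_{j-1}$ for $j\ge1$. Summation by parts yields

$$T-\sum_ja_je_j-2S(q)=-\sum_{j=1}^k\Big(\frac1{m_{j-1}}-\frac1{m_j}\Big)(\zeta_j-1-\ln\zeta_j)\le0 .$$

Thus, for large $n$,

$$Q(0,a,\theta)\le NS(\mathbf q)+o(n)-\frac{\varepsilon n}4\sum_{l,j} a_{l,j}. \tag{14}$$

Since $U\le0$, $\Psi$ is non-increasing in $t$. Hence $Q$ attains its maximum, at a point where $a$ is bounded uniformly in $n$.

**The GG identities hold at the maximum.** We have $0\le\partial_{\theta_p}\Psi\le2s_n^24^{-p}\theta_p$. So every $\theta_p$ lies in $[1,4/3]$ at the maximum. Maximality then gives

$$0\le\Psi(\theta_p+\delta)-\Psi(\theta_p)-\delta\,\partial_{\theta_p}\Psi\le4s_n^24^{-p}\delta^2\qquad(|\delta|\le1/2).$$

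Letting $\delta\to0$ shows that $\mathbb E\langle(h_p-\langle h_p\rangle)^2\rangle\le8$.

The random logarithm in $\Psi$ has variance $O(n)$, by fact 2, Gaussian concentration and bounded differences. It is also convex in $\theta_p$. Comparing its derivative with difference quotients, we find that this derivative differs from $\partial_{\theta_p}\Psi$ by $O(s_n^2\delta+\sqrt n/\delta)$ in $L^1$. The choice $\delta=n^{1/4}/s_n$ gives

$$\mathbb E\langle|h_p-\mathbb E\langle h_p\rangle|\rangle=O(n^{1/4})=o(s_n)$$

for each fixed $p$. Gaussian integration by parts in $\mathbb E\langle Fh_p(w^1)\rangle$ now yields the GG identities.

**The maximum is at $t=0$ for large $n$.** Suppose instead that $t>0$ along a subsequence, and let $\mathbf q'$ be a limiting path as in A.3. By (12), the condition $\partial_tQ\ge0$ gives $V_U(\mathbf q')\ge V_U(\mathbf q)+\varepsilon'$. The condition $\partial_{a_{l,j}}Q\le0$ reads

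$$\mathbb E\big\langle R_l^{12}\,\mathbf 1\{\omega^1\wedge\omega^2\ge j\}\big\rangle\ge\int_{m_{j-1}}^1q_l-\varepsilon .$$

By fact 3 the event has probability $1-m_{j-1}$, so the left side is asymptotically at most $\int_{m_{j-1}}^1q'_l$.

The function $x\mapsto\int_x^1q_l'$ is concave, and $x\mapsto\int_x^1q_l$ is affine between grid points. Hence $\int_x^1(q_l-q'_l)\le\varepsilon$ for all $x$. By (11), $V_U(\mathbf q')<V_U(\mathbf q)+\varepsilon'$, a contradiction.

It follows from (14) that $Q(\alpha,0,\mathbf 1)\le NS(\mathbf q)+o(n)$. Letting $\varepsilon,\varepsilon'\to0$ proves the upper bound.

### B.2 Lower bound

Let $\Psi_n(t)=\mathbb E\ln\int dw\,e^{H_t+s_nh_\theta}$ for spheres in $\mathbb R^n$, and let $\langle\cdot\rangle$ be the Gibbs measure at $t=\alpha N$. We bound the telescoping increments $\Psi_n(\alpha N+\alpha K)-\Psi_{n-1}(\alpha N)$.

Write $w_l=(\sqrt{1-\sigma_l^2/n}\;w'_l,\ \sigma_l/\sqrt n)$. Under $dw$, the $w_l'$ are uniform unit vectors in $\mathbb R^{n-1}$, independent of $\sigma$. Let $Z(\sigma)$ be the integral over $w'$ at fixed $\sigma$.

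On this slice, the overlaps of $w_l$ and those of $w'_l$ differ by at most $2\sigma_l^2/n$. Gaussian interpolation of the $O(n)$ pattern fields and of $h_\theta$ gives

$$|\mathbb E\ln Z(\sigma)-\Psi_{n-1}(\alpha N)|\le C|\sigma|^2+o(1).$$

Apply Jensen's inequality to the law of $\sigma$ tilted by $e^{-|\sigma|^2/2\varepsilon}$. Its normalization tends to $(1+1/\varepsilon)^{-K/2}$, and the tilted mean of $|\sigma|^2$ is at most $K\varepsilon+o(1)$. We get

$$\Psi_n(\alpha N)+\mathbb E\ln\langle e^{-|\sigma|^2/2\varepsilon}\rangle\ge\Psi_{n-1}(\alpha N)-\frac K2\ln(1+1/\varepsilon)-C\varepsilon-o(1).$$

By rotational invariance we may replace $\sigma_l$ by $\sqrt n\,w_l\cdot\xi_l/|\xi_l|$ for a fresh pattern. Since $|\xi_l|/\sqrt n\to1$, the truncation in A.3 lets us replace it by $\tau_l(w)$ at a cost $o(1)$. The increment is therefore at least $B_n(\theta)-C\varepsilon-o(1)$, where

$$B_n(\theta)=\mathbb E\ln\langle e^{H'_{\alpha K}}\rangle-\mathbb E\ln\langle e^{-|\tau|^2/2\varepsilon}\rangle-\frac K2\ln(1+1/\varepsilon)$$

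and $H'$ uses fresh patterns. The quantity $B_n$ is uniformly bounded.

Let the $\theta_p$ be independent and uniform on $[1,2]$. The errors in the GG identities then vanish in $L^1(d\theta)$ [22, Section 3.2; 23]. We can therefore select a subsequence and values of $\theta$ for which the identities hold and $\lim B_n(\theta)\le\liminf\mathbb E_\theta B_n$. By (12) and (13), this limit equals $K[\alpha V_U(\mathbf q)+S_\varepsilon(\mathbf q)]$ for some $\mathbf q$, where

$$S_\varepsilon(\mathbf q)=\frac1{2K}\sum_l\int_0^1\Big[\frac1{\lambda_l(t)+\varepsilon}-\frac1{1-t+\varepsilon}\Big]dt .$$

Summing the increments gives $\liminf N^{-1}\mathbb E\ln Z_U\ge\inf[S_\varepsilon+\alpha V_U]-C\varepsilon$.

The functions $S_\varepsilon$ are continuous on the compact set of paths and increase to $S$ as $\varepsilon\downarrow0$. So these infima converge to $\inf[S+\alpha V_U]$. ∎

## C Proof of Lemma 2

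We fix the label and write $A=A_y$.

### C.1 Sampling

Put $L'=2L+4$, and call $d\in(0,1]^K$ *spread* if $\prod_ld_l\ge e^{-L'K}$. Let $a_l$ be independent centered Gaussians of variance $1-d_l^2$, and let $z$ be an independent standard Gaussian vector. Define

$$p(a)=\mathbb P_z\big((a_l+d_lz_l)_{l\le K}\in B\big).$$

We allow the target $B=B_w$ to depend on $w$, and put $X=G(\tau(w)\in B_w)$. Let $T(t)$ be the supremum of $\mathbb P(p(a)<e^{-t})$ over all $w$ and all spread $d$. We claim that, for $1\le t\le\frac14\ln n$ and large $n$,

$$\mathbb P(X\le e^{-2t}/4)\le4T(t)+2\exp(-e^t/2)+e^{-N/2}. \tag{15}$$

Draw $M=\lceil e^{2t}\rceil$ independent samples $w^i$ from $G$. Let $d_l^i$ be the distance of $w_l^i$ from the span of $w_l^1,\dots,w_l^{i-1}$. This span has dimension at most $\sqrt n$. Under the uniform measure $d_l^2$ has a Beta law, which gives $\mathbb E\,d_l^{-n/2}\le e^n$. By Markov's inequality and the density bound, each $d^i$ fails to be spread with probability at most $e^{-N}$.

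Fix spread samples and reveal $\tau(w^1),\tau(w^2),\dots$ in turn. The conditional probability $p_i$ that $\tau(w^i)\in B_{w^i}$ has the law of $p(a)$. By Markov's inequality, at least half of the $p_i$ are at least $e^{-t}$, except with probability $2T(t)$. The probability that this happens and that no sample hits its target is at most $(1-e^{-t})^{M/2}$.

On the other hand, the probability of no hit is $\mathbb E(1-X)^M\ge\frac12\mathbb P(X\le1/(2M))$. This proves (15).

Suppose that each $B_w$ contains a cube from a fixed finite family. Then $\ln(1/p)\le C_K(1+|a|^2)$, so $T$ decays exponentially. For some $c=c_K>0$ we get

$$\mathbb P(X\le n^{-1/2}/4)\le n^{-c}. \tag{16}$$

### C.2 The far tail

Let $J=\lceil\ln^4n\rceil$. We show that

$$\mathbb P\big(G(\tau\in A)<n^{-J}\big)\le n^{-3}. \tag{17}$$

Write the pattern as $J^{-1/2}\sum_{j\le J}\xi^{(j)}$ with independent standard summands, and fix an interior point $\tau^*$ of $A$. We reveal the summands one at a time and condition the measure at each step.

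At step $j$, consider the $w$ for which every $w_l\cdot\xi_l^{(j)}$ has modulus in $[1,2]$ and points from the current partial sum towards $\tau^*_l$. If this set has mass at least $1/n$ under the current measure, condition on it. Otherwise call the step a failure and condition on $\max_l|w_l\cdot\xi_l^{(j)}|\le\ln n$. By Markov's inequality, the latter set has mass at least $1/2$ except with super-polynomially small probability.

All densities stay below $e^{LN}n^J\le e^{(L+1)N}$. By (16), each step fails with conditional probability at most $n^{-c}$. For a suitable constant $r$, the probability of more than $r$ failures is therefore at most $(Jn^{-c})^r\le n^{-4}$.

A success replaces the distance $\delta$ of a coordinate from $\tau_l^*$ by at most $\max(\delta-J^{-1/2},2J^{-1/2})$. A failure adds at most $J^{-1/2}\ln n$. The final distance is thus $O(J^{-1/2}\ln n)=o(1)$. The surviving set has mass at least $n^{-J}$ and is mapped into $A$, which proves (17).

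We now bound $\mathbb EY^2$. By (16) and (17), the event $X\le n^{-1/2}/4$ contributes at most $n^{-c}(J\ln n)^2+n^{-3}(LN)^2=o(1)$. The rest is controlled by (15). This proves the lemma at fixed $K$. For uniformity in $K$, it suffices to show that $T(t)\le C/t^3$ when $B=A$, with $C$ independent of $K$.

### C.3 Uniformity in the width

We show that $\mathbb E\ln^3(1/p)\le C$. The constants in this subsection do not depend on $K$ or $d$.

Fix a small $\vartheta>0$, and call unit $l$ *frozen* if $d_l<d_*:=e^{-L'/\vartheta}$. At most $\vartheta K$ units are frozen. The function $\ln^3(1/p)$ is convex on $(0,1]$, so moving variance from $d_lz_l$ to $a_l$ can only increase its mean. We may thus assume that $d_l=d_*$ for all other units.

*A crude bound.* Forcing every field into its favourable interval $I_\pm$ gives $\ln(1/p)\le Ce^{2L'K}(K+|a|^2)$.

Now suppose that $\sum_{\rm frozen}(2+|a_l|)\le c_1K$, with $c_1$ small. It is then enough to force the non-frozen fields and to require $|z_l|\le1$ for the frozen ones. The former contribute at least $c_0K/2$ to $\sqrt K u$, and the latter at least $-c_0K/4$. In this case $\ln(1/p)\le C(K+|a|^2)$.

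By Gaussian concentration, the supposition fails with probability at most $e^{-(c_1-3\vartheta)^2K/2\vartheta}$. This is below $e^{-16L'K}$ for small $\vartheta$. The Cauchy–Schwarz inequality gives $\mathbb E\ln^4(1/p)\le CK^4$.

*A typical bound.* Call a unit *active* if it is not frozen and $|a_l|\le1$. Outside an event of exponentially small probability there are at least $K/4$ active units.

Given $a$, the variables $\varphi(a_l+d_lz_l)$ have bounded central third moments. For active units their variance is at least some $v>0$. By Chebyshev's inequality, the centered contribution of the inactive units to $u$ is at least $-C$ with probability at least $1/2$.

Split the active units into $b\le\sqrt K$ blocks of size at least $K/8b$. By the Berry–Esseen theorem, each centered block sum exceeds its standard deviation with probability at least $1/10$. If all of them do, the active units contribute at least $\sqrt{vb/8}$ to $u-\mathbb E[u|a]$. Hence

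$$p\ge\tfrac12\,10^{-b}\qquad\text{for}\qquad b=\big\lceil8\,(|\kappa|+|\mathbb E[u|a]|+C)^2/v\big\rceil,$$

provided that $b\le\sqrt K$.

Every moment of $u$, and hence of $b$, is bounded uniformly in $K$. So the typical bound applies outside an event of probability $O(K^{-12})$, and it contributes $O(1)$ to $\mathbb E\ln^3(1/p)$. By Hölder's inequality, the exceptional event contributes at most $(CK^4)^{3/4}\,O(K^{-3})=O(1)$. ∎

## D Estimates for the UNSAT phase

### D.1 Proof of Lemma 3

Put $m=1/(2W)$, $\eta=W^{-2}$ and $\beta=W^6$. Choose $j$ with $m_{j-1}\le m<m_j$. Since $1/W\le\int(1-q_l)\le m+1-q_{l,j}$, the remaining variances $v_l=1-q_{l,j}$ are at least $m$. Let $f^\beta$ and $f^A$ be the functions $f_j$ for the soft and the hard potential.

The function $e^{mf_j}$ is an iterated $L^{m_i/m}$ norm of $e^{mU}$ over the levels $i\ge j$, and all exponents are at least $1$. Moreover $e^{-m\beta\rho(\tau)}\le\mathbf 1_A(\tau+\eta\mathbf 1)+e^{-m\beta\eta}$. Minkowski's inequality gives

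$$e^{mf^\beta(h)}\le e^{mf^A(h+\eta\mathbf 1)}+e^{-m\beta\eta}.$$

The iterated norm dominates the $L^1$ norm, and $A$ contains a translated orthant. So the first term on the right is at least $e^{-C(1+|h_-|^2)/m}$, where $h_-$ is the coordinatewise negative part. Therefore

$$f^\beta(h)\le f^A(h+\eta\mathbf 1)+r(h),\qquad r(h)=2W\ln\big(1+e^{2CW(1+|h_-|^2)-W^3/2}\big). \tag{18}$$

To remove the shift, let $\chi=1-1/W$. For a Gaussian $z$ of variance $v$, the Cameron–Martin formula and Hölder's inequality give

$$\mathbb Ee^{\chi F(z+\delta)}\le\big(\mathbb Ee^{F(z)}\big)^\chi e^{W\delta^2/2v}.$$

The same holds for a vector, with the costs of the coordinates added. Apply this at the levels $i=k,\dots,j$, with shifts $\delta_{i,l}=\eta\operatorname{Var}(z_{i,l})/v_l$. The hard potential is unchanged when multiplied by $\chi$, so

$$f^A(h+\eta\mathbf 1)\le\chi f^A(h)+\frac{DW\eta^2}{2m^2}=\chi f^A(h)+\frac{2D}W . \tag{19}$$

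Let $\mathcal T$ be the map $f_j\mapsto V$ given by the remaining levels of (2). It is monotone and convex, commutes with adding constants, and vanishes at $0$. Hence

$$\mathcal T(\chi f^A)\le\chi\,\mathcal T(f^A),\qquad \mathcal T(f^\beta-r)\ge\mathcal T(f^\beta)-\mathbb E\,r(X_j),$$

where $X_j$ is the tilted chain of A.2 for the soft potential.

Each tilt is increasing in every coordinate, and $r$ is decreasing. Harris' inequality, applied level by level, bounds $\mathbb E\,r(X_j)$ by the untilted Gaussian average of $r$. That average tends to $0$ as $W\to\infty$, uniformly in the path. Combining this with (18) and (19) gives $V_{-\beta\rho}\le\chi V_A+o(1)$. ∎

### D.2 Proof of Lemma 4

For a fixed pair, $\mathbb E|u(w)-u(w')|\le C\sqrt r$. The constraint on the pair factorizes over the units. By symmetrization and contraction [21], the remaining part of the expected supremum is at most $2\sqrt K\,\mathcal R/P$, where

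$$\mathcal R=\mathbb E\sup_{|v-v'|\le r}\sum_\mu\epsilon_\mu\big[\varphi(v\cdot\xi^\mu)-\varphi(v'\cdot\xi^\mu)\big]$$

and $v,v'$ are unit vectors in $\mathbb R^n$. We treat the Lipschitz part of $\varphi$ and each jump separately.

The Lipschitz part defines a process with sub-Gaussian increments of size $C\sqrt P\,|v-v'|$. Dudley's entropy integral bounds its contribution by

$$C\sqrt{nP}\int_0^r\sqrt{\ln(3/t)}\,dt\le C\sqrt{nP}\,r^{1/4}.$$

For a jump, the process is indexed by half-spaces. Let $\hat\sigma^2$ be the largest fraction of patterns on which two half-spaces with $|v-v'|\le r$ disagree. Their symmetric differences form a class of VC dimension $O(n)$, so $\mathbb E\hat\sigma^2\le Cr+C\sqrt{n/P}$.

By Haussler's bound, the empirical $L^2$ covering numbers of half-spaces are at most $(C/t)^{Cn}$. Given the patterns, Dudley's integral up to $\hat\sigma$ is then at most $C\sqrt{nP}\,\hat\sigma^{1/2}$.

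By Jensen's inequality, $\mathcal R\le C\sqrt{nP}\,(r+\sqrt{n/P})^{1/4}$. Substituting $P=\lfloor\alpha Kn\rfloor$ proves the lemma. ∎
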